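\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\St}{\mathrm{St}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
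\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The trace formula for Steinberg cusp forms]{The trace formula for Steinberg cusp forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a global function field, and fix a place $u$. Hecke operators on the homology of $u$-arithmetic subgroups define a linear form on the cocenter of the adelic Hecke algebra. For simple, simply connected $G$, this form gives the character of the cusp forms that are Steinberg at $u$. We compute it with no hypothesis on the characteristic: it is a finite sum of integrals over closed orbits in $G$ and its Levi subgroups, weighted by Euler characteristics of centralizers. For simple, simply connected groups we deduce the simple trace formula assumed by Gross, its stability, and a global Jacquet--Langlands correspondence for Steinberg forms between arbitrary inner forms.
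\end{abstract}

\maketitle

\section*{\bf Introduction}

\subsection{} An invariant distribution on a reductive group over a non-archimedean local field is a linear form on the cocenter of its Hecke algebra. He and Kim \cite{HK} split the depth $r$ rigid cocenter along semisimple classes, and so expand the linear forms on it in explicit orbital integrals. They end by comparing the elliptic cocenters of $PGL_2$ and its inner form, and ask for such comparisons in higher rank. (For the relation of cocenters with representations, see \cite{CH,He}.) Their argument needs a rational Jordan decomposition, tame tori and convergent orbital integrals. In small positive characteristic the first two fail, and the third is delicate \cite{KP}.

The classical way to compare inner forms is to expand automorphic traces in orbital integrals. Over function fields the same difficulties obstruct this. Gross \cite{Gr} had to assume the simple trace formula there in order to count cusp forms, and the lack of a stable trace formula is pointed out in \cite{GHS}. In this paper we obtain such an expansion, for every group and in every characteristic, when one local component is the Steinberg representation.

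\subsection{}\label{intro: L} Let $F$ be a global function field of characteristic $p$, let $u$ be a place, and let $G$ be a connected reductive $F$-group. Put $\Gamma=G(F)$ and $\cG=G(\A^u)$. Let $\cS$ be the augmented chain complex of the Tits building of $G$ over $F$, with the empty simplex in degree $0$. For $f\in C_c^\infty(\cG)$ set
\begin{align*}
L^G(f)&=\sum_i(-1)^i\tr\big(f\mid H_i(\Gamma,C_c^\infty(\cG))\big),\\
L_c^G(f)&=\sum_i(-1)^i\tr\big(f\mid H_i(\Gamma,\cS\otimes C_c^\infty(\cG))\big).
\end{align*}
We will see that these representations of $\cG$ are admissible.

Call $G$ \emph{simple} if it is absolutely almost simple and simply connected. In that case let $d_v$ be its $F_v$-rank, and let $\cA(G)$ be the space of cusp forms orthogonal to the constants. For a finite set $\Sigma$ of places put $\cA_\Sigma(G)=\Hom_{G(F_\Sigma)}(\St_\Sigma,\cA(G))$. By a theorem of Harder (see \S\ref{subsec: simple}),
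\begin{equation}\label{eq: harder}
L^G(f)=\int_\cG f+(-1)^{d_u}\tr(f\mid\cA_u(G)).
\end{equation}

\subsection{} Finite reductive groups suggest the answer. There the value of the Steinberg character at $g$ is, up to sign, the reduced Euler characteristic of the fixed locus of $g$ in the Tits building. It vanishes unless $g$ is semisimple, and then it is, up to sign, the degree of the Steinberg representation of the connected centralizer. Thus the character is supported on closed orbits, and its values are read off from centralizers. The same will be true of $L_c^G$.

\subsection{} Following Serre \cite{Se2}, call $\g\in\Gamma$ \emph{completely reducible} if every parabolic $F$-subgroup containing $\g$ has a Levi $F$-subgroup containing $\g$. Semisimple elements have this property. In $GL_n$ it means that $F[\g]$ is a product of fields, separable or not.

Let $\Gamma_\g$ be the centralizer of $\g$ in $\Gamma$. Let $G_\g$ be the largest smooth connected $F$-subgroup centralizing $\g$, and $A_\g$ its maximal central split torus. Put
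\[
\iota(\g)=[\Gamma_\g:G_\g(F)],\qquad O_\g(f)=\int_{G_\g(\A^u)\backslash\cG}f(y^{-1}\g y)\,dy.
\]
The group $G_\g$ need not be reductive. Its Euler characteristic $\chi(G_\g)$ is defined in \S\ref{subsec: euler}. When $A_\g=1$ it is the volume of $G_\g(F)\backslash G_\g(\A)$, with the Euler--Poincar\'e measure at $u$. Constant terms $f_P$ are normalized in \S\ref{subsec: euler} as well.

\begin{theoremA}[\S\ref{subsec: proof A}]\label{thmA}
For every connected reductive $G$ and every $f\in C_c^\infty(\cG)$,
\[
L_c^G(f)=\sum_{\g}(-1)^{\dim A_\g/A_G}\,\frac{\chi(G_\g)}{\iota(\g)}\,O_\g(f),
\qquad
L^G(f)=\sum_{P=MN}L_c^M(f_P).
\]
Here $\g$ runs over the completely reducible conjugacy classes of $\Gamma$, and $P$ over the standard parabolic $F$-subgroups. Each integrand has compact support, and only finitely many terms are nonzero.
\end{theoremA}

A function $f_v$ is \emph{elliptic} if its class lies in the elliptic cocenter, that is, if its constant terms vanish in the cocenters of all proper Levi subgroups. We write $\deg$ for the formal degree.

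\begin{theoremA}[\S\ref{subsec: simple}]\label{thmB}
Let $G$ be simple.
\begin{enumerate}
\item If $f=f_v\otimes f^v$ with $f_v$ elliptic for some $v\ne u$, then
\[
\int_\cG f+(-1)^{d_u}\tr(f\mid\cA_u(G))=\sum_{\g}\frac{\chi(G_\g)}{\iota(\g)}\,O_\g(f),
\]
where $\g$ runs over the completely reducible classes with $A_\g=1$.
\item Let $\Sigma\ni u$ be a finite set of at least two places. Let $\pi_v$, $v\in\Sigma$, be Steinberg or supercuspidal, with $\pi_u=\St_u$. Let $U=\prod_{w\notin\Sigma}U_w$ be a compact open subgroup with some $U_w$ pro-$p$. Then the multiplicity of $\otimes_{v\in\Sigma}\pi_v$ in $\cA(G)^U$ is
\[
\frac{\vol(G(F)\backslash G(\A))}{\vol(U)}\prod_{v\in\Sigma}\deg\pi_v-\epsilon,
\]
where $\epsilon=\prod_{v\in\Sigma}(-1)^{d_v}$ if every $\pi_v$ is Steinberg, and $\epsilon=0$ otherwise.
\end{enumerate}
\end{theoremA}

Let $G'$ be an inner twist of $G$. We say that $f=\otimes_{v\ne u}f_v$ and $f'=\otimes_{v\ne u}f'_v$ \emph{match} if, for each $v\ne u$, the functions $f_v$ and $f'_v$ have the same regular semisimple stable orbital integrals. A stable class missing from one of the groups is assigned the integral $0$ there.

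\begin{theoremA}[\S\ref{sec: inner}]\label{thmC}
Let $G$ be simple and let $G'$ be an inner twist of $G$.
\begin{enumerate}
\item If $f$ and $f'$ match, then $L_c^G(f)=L_c^{G'}(f')$. In particular $L_c^G$ is stable, and so is the formula of Theorem \ref{thmB}(1).
\item Let $\Sigma$ be a finite set of at least two places, outside which the twist is trivial. Then $\cA_\Sigma(G)\cong\cA_\Sigma(G')$ as representations of $G(\A^\Sigma)=G'(\A^\Sigma)$.
\end{enumerate}
\end{theoremA}

Part (2) is a global Jacquet--Langlands correspondence that preserves multiplicities. We also obtain limit multiplicities, and hence globalize all discrete series of simple groups (Corollary \ref{cor: limit}).

\subsection{} Over number fields, Theorem \ref{thmA} corresponds to the Lefschetz formulas of Arthur \cite{Ar} and Goresky--Kottwitz--MacPherson \cite{GKM}. Theorems \ref{thmB} and \ref{thmC} correspond to results of Kottwitz \cite{Ko}, Gross \cite{Gr} and Labesse \cite{Lab}. Over function fields, formulas of this kind for $GL_n$ are due to Drinfeld and Laumon; see \cite{Lau}. For general groups one has the Deligne--Kazhdan formula, which requires a supercuspidal component and a component with regular elliptic support, and so omits the identity element. One also has the non-invariant formula of Labesse--Lemaire \cite{LL}, whose unipotent part is studied in \cite{Lem}.

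We do not obtain the full invariant or stable trace formula. The Steinberg place is essential to our method, and Theorem \ref{thmC}(1) takes the matching functions as given.

\subsection{} In \S\ref{sec: prelim} and \S\ref{sec: cr} we express reduction theory through a concave height function. Its maximum is a form of the canonical reduction of Behrend \cite{Be}; compare \cite{Gra,BKW}. In \S\ref{sec: descents} we compose $\g$ with the flow toward this maximum. Perturbing a Hecke correspondence near the boundary is an idea from the topological trace formula \cite{GM}. We show by convexity that the resulting fixed point index is the Euler characteristic of the centralizer acting on the fixed locus of $\g$ in the Tits building, in the spirit of Brown \cite{Br}. This locus is contractible unless $\g$ is completely reducible, so no Jordan decomposition or unipotent orbital integral is needed.

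Theorems \ref{thmA} and \ref{thmB} are proved in \S\ref{sec: TF}. In \S\ref{sec: inner} we compare the regular terms by the method of Kottwitz. Iwahori--Hecke operators at auxiliary places then force the remaining terms to agree, which avoids the Galois cohomology of non-reductive centralizers. Examples are in \S\ref{sec: ex}.

\subsection*{\bf Notation and Conventions}
All coefficients are complex, and $\A^u$ denotes the adeles away from $u$. For a smooth connected affine $F$-group $H$, let $A_H$ be the maximal central split torus and $\fa_H=X_*(A_H)\otimes\mathbb R$. Let $H(F_u)^1$ be the common kernel of the $|\xi|_u$, where $\xi$ runs over the $F$-characters of $H$. The idempotent of a compact open subgroup $U$ is $e_U$. If a group $Z$ permutes cells, $Z_\sigma$ is the setwise stabilizer of $\sigma$.

\section{\bf Preliminaries}\label{sec: prelim}

\subsection{Buildings}
Fix a rational inner product on the cocharacter space of a maximal $F$-torus of $G$, invariant under the Weyl and Galois groups. It gives a metric to every building below.

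Let $\cV$ be the set of real $F$-cocharacters $\la$ orthogonal to $\fa_G$, where $\la$ is identified with its conjugates under its parabolic subgroup $P_\la(F)$. Any two points lie in a Euclidean apartment, in which $d(\la,\la')$ and $\ip\la{\la'}$ are computed. The space $\cV$ is divided into simplicial cones, called \emph{faces}. We call the primitive cocharacters on their edges \emph{vertices}. Distinct vertices of a face are not $\Gamma$-conjugate, and their inner product is nonnegative. The unit sphere $\cT$, with its weak topology, is the Tits building. The fixed sets $\cV^\g$ and $\cT^\g$ are convex subcomplexes. Let $\cS^\g\subset\cS$ be the augmented chain complex of $\cT^\g$.

Let $X$ be the extended building of $G(F_u)$ modulo $\fa_G$. It is the product of the reduced building and a Euclidean space on which $G(F_u)$ acts through a lattice. Cutting the second factor into parallelotopes makes $X$ a locally finite CAT(0) polyhedral complex. By the product formula, $\Gamma$ acts properly on $X\times\cG$.

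For $x\in X$ and $\la\in\cV$, let $x+\la$ be the point at distance $|\la|$ from $x$ on the ray in the direction $\la$. Then
\begin{equation}\label{eq: flow}
d(x+\la,x'+\la')\le d(x,x')+d(\la,\la').
\end{equation}

Let $X_\g$ be the set where $d(x,\g x)$ is minimal. It is nonempty, closed and convex \cite[II.6]{BH}, and $X_\g+\cV^\g\subset X_\g$ by \eqref{eq: flow}. In an apartment containing a closed cell $\sigma$ and $\g\sigma$, the vector $\g x-x$ is an affine function of $x\in\sigma$. So $X_\g\cap\sigma$ is a polytope, and $X_\g$ inherits a cell structure.

\subsection{Heights}

\begin{lemma}\label{lem: height}
There is a $\Gamma$-invariant function $\beta$ on $\cV\times X\times\cG$, right invariant under a compact open subgroup $U_0\subset\cG$, with the following properties.
\begin{enumerate}
\item It is concave in $\la$, and linear on each closed face.
\item It is concave in $x$, and affine on each cell. Moreover
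\[
\beta(\la,x+\la',y)\ge\beta(\la,x,y)+\ip\la{\la'},
\]
with equality if $\la,\la'$ lie in a common closed face.
\item $|\beta(\la,x,y)-\beta(\la,x',yg)|\le|\la|\,(d(x,x')+c(g))$, where $c$ is bounded on compact subsets of $\cG$ and $c(1)=0$.
\item If a cocharacter $\varpi$ represents a vertex, there is $a\in\varpi(F_u^\times)$ with $\beta(\la,ax,y)=\beta(\la,x,y)-\ip\la\varpi$ on every closed face containing $\varpi$.
\item For each $z\in X\times\cG$, only finitely many vertices have $\beta(\varpi,z)>0$.
\item For each $R$, the set of $z$ with $\beta(\la,z)\le R|\la|$ for all $\la$ is compact modulo $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a maximal $F$-split torus and $\fa\subset\cV$ its apartment. Put $\cB_u=X$, and let $\cB_v$ be the reduced building for $v\ne u$. Choose $o_v\in\cB_v$ in an apartment whose torus contains $S$, with $o_v$ fixed by $G(\cO_v)$ for almost all $v$. For $\la\in\fa$ and $z=(x,y)$, put $z_u=x$, $z_v=y_vo_v$ and
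\[
b_v(\la,z_v)=\lim_{t\to\infty}|\la|\big(t|\la|-d(z_v,o_v+t\la)\big),\qquad
\beta(\la,z)=\sum_v\frac{\deg v}{\deg u}\,b_v(\la,z_v).
\]
By the product formula, $\beta(\la,\cdot)$ is $P_\la(F)$-invariant. For $n\in N_G(S)(F)$, the difference $\beta(n\la,nz)-\beta(\la,z)$ is linear in $\la$ and independent of $z$. It defines a cocycle of the finite Weyl group, hence a coboundary. We remove it by translating $o_u$ by an element of $\fa$. Then $\beta$ extends to a $\Gamma$-invariant function on $\cV\times X\times\cG$.

Let $\rho_C$ be the retraction of $\cB_v$ onto the chosen apartment from a chamber $C$ at its infinity. Then $b_v(\la,z_v)\le\ip\la{\rho_C(z_v)-o_v}$, with equality for $\la\in\overline C$. So $b_v$ is a minimum of linear functions of $\la$, which gives (1).

Statements (2)--(4) are standard properties of Busemann functions. For the inequality in (2), note that $t\mapsto\beta(\la,x+t\la',y)$ is concave with asymptotic slope $\ip\la{\la'}$.

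Up to a positive factor and a bounded term, $\delta\mapsto-\beta(\delta\varpi,z)$ is an ample Weil height on $(G/P_\varpi)(F)$. So (5) is Northcott's theorem. Finally, by reduction theory \cite{Ha69,Sp}, every $z$ has a $\Gamma$-translate in a fixed Siegel set. There the simple roots of the torus component are bounded below, and the condition in (6) bounds the fundamental weights above. Hence the torus component is bounded modulo $A_G(F_u)$.
\end{proof}

\subsection{Constant terms and Euler characteristics}\label{subsec: euler}
For a standard $P=MN$, use an Iwasawa decomposition $dg=dm\,dn\,dk$ of $\cG$ and put
\[
f_P(m)=\iint f(k^{-1}nmk)\,dn\,dk.
\]
For an admissible representation $W$ of $M(\A^u)$, the number $\tr(f_P\mid W)$ is the trace of $f$ on the unnormalized induction of $\delta_P\otimes W$.

Let $Z$ be a discrete group. For a finitely generated projective $\C Z$-module, let $\chi_Z$ be the value at $1$ of its Hattori--Stallings rank \cite{Sta}. It extends to complexes quasi-isomorphic to bounded complexes of such modules. A module induced from a character of a finite subgroup $Z_0$ has $\chi_Z=1/|Z_0|$, and $\chi_{Z'}=[Z:Z']\chi_Z$ for $Z'$ of finite index.

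Let $J$ be a unimodular totally disconnected group acting properly and cocompactly on a contractible polyhedral complex $B$. Its Euler--Poincar\'e measure is
\[
\mu_\EP=\sum_{\sigma\in J\backslash B}(-1)^{\dim\sigma}\vol(J_\sigma)^{-1}\,dj;
\]
see \cite{Se1}. It does not depend on $B$, since the chains of $B$ form a projective resolution of the trivial representation. For a lattice $Z\subset J$ we have the absolutely convergent formula
\begin{equation}\label{eq: EP}
\mu_\EP(Z\backslash J)=\sum_{\sigma\in Z\backslash B}\frac{(-1)^{\dim\sigma}}{|Z_\sigma|}.
\end{equation}

For $H=G_\g$ with $\g$ completely reducible, Proposition \ref{prop: coefficient} shows that this applies to $J=H(F_u)^1$. Choose a compact open subgroup $V\subset H(\A^u)$ and put
\[
\chi(H)=\vol(V)\sum_{h\in H(F)\backslash H(\A^u)/V}\mu_\EP\big((H(F)\cap hVh^{-1})\backslash H(F_u)^1\big).
\]
This is independent of $V$. Here we use Conrad's theorems \cite[Theorems 1.3.1 and 1.3.6]{Co}: for every smooth connected affine $H$, the index set is finite and $H(F)\backslash H(\A)^1$ has finite volume.

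\section{\bf Instability and Completely Reducible Elements}\label{sec: cr}

\subsection{The direction of instability}
For $z=(x,y)$ put $\Psi_z(\la)=\beta(\la,z)-|\la|^2/2$.

\begin{proposition}\label{prop: mu}
For $\g\in\Gamma$, the function $\Psi_z$ has a unique maximum point $\mu_\g(z)$ on $\cV^\g$. Put $m_\g=|\mu_\g|$.
\begin{enumerate}
\item $\la=\mu_\g(z)$ if and only if $\beta(\la',z)\le\ip{\la'}\la$ on all closed faces of $\cV^\g$ containing $\la$, with equality at $\la'=\la$. The inequality then holds on all of $\cV^\g$, with equality on the smallest closed face containing $\la$.
\item $\mu_\g(x+t\mu_\g(z),y)=(1+t)\mu_\g(z)$ for $t\ge0$.
\item Let $z'=(x',yg)$ and $e=d(x,x')+c(g)$. Then $|m_\g(z)-m_\g(z')|\le e$ and $d(\mu_\g(z),\mu_\g(z'))\le Ce$, where $C$ depends only on $\cV$. The function $m_\g$ is convex on each cell.
\end{enumerate}
\end{proposition}

\begin{proof}
On a closed face, $\Psi_z$ is maximal at $\la$ exactly when the linear function $\beta(\cdot,z)-\ip\cdot\la$ is nonpositive there and vanishes at $\la$. It then vanishes on the smallest closed face containing $\la$, so the vertices of that face have $\beta>0$. By Lemma \ref{lem: height}(5) there are finitely many such $\la$, and the maximum exists.

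Strict concavity gives uniqueness and the criterion in (1). For any $\la'\in\cV^\g$ and $t>0$, we have $\beta(\la+t\la',z)\ge\beta(\la,z)+t\beta(\la',z)$ in a common apartment. Letting $t\to0$ in $\Psi_z(\la+t\la')\le\Psi_z(\la)$ completes (1). Statement (2) follows from (1) and Lemma \ref{lem: height}(2).

By (1), $m_\g(z)$ is the maximum of $\beta(\cdot,z)$ on the unit ball of $\cV^\g$. This gives the claims on $m_\g$. The difference $\Psi_z-\Psi_{z'}$ is linear on faces and bounded by $e|\la|$, so it is $Ce$-Lipschitz. By concavity of $\beta$,
\begin{equation}\label{eq: strong}
\Psi_z(\mu_\g(z))-\Psi_z(\la)\ge\tfrac12d(\mu_\g(z),\la)^2\qquad(\la\in\cV^\g).
\end{equation}
Take $\la=\mu_\g(z')$ and add the same inequality with $z,z'$ exchanged. This proves (3).
\end{proof}

We write $\mu=\mu_1$ and $m=m_1$. The map $\mu$ is $\Gamma$-equivariant. Note that $\g$ is completely reducible if and only if every point of $\cT^\g$ has an antipode in $\cT^\g$. Equivalently, every point of $\cV^\g$ is represented by a real cocharacter of $G_\g$.

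\begin{lemma}\label{lem: compact}
Fix $\g\in\Gamma$, $r>0$ and a compact set $\Omega\subset\cG$. Let $\cD$ be the set of $(x,y)$ with $d(x,\g x)\le r$ and $y^{-1}\g y\in\Omega$.
\begin{enumerate}
\item A subset of $\cD$ on which $m_\g$ is bounded is relatively compact modulo $G_\g(F)$.
\item If $\g$ is completely reducible, then $\cD$ is relatively compact modulo $G_\g(F)\,G_\g(F_u)$, where the second factor acts only on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in\cD$, the point $\g\mu(z)=\mu(\g x,y\cdot y^{-1}\g y)$ is at bounded distance from $\mu(z)$. Write $\mu(z)=\sum t_i\varpi_i$ in terms of the vertices of its face. The coefficient of a given vertex is a Lipschitz function on $\cV$, uniformly in the vertex. So there is $t_0>0$ such that, whenever $t_i>t_0$, the face of $\g\mu(z)$ also has $\varpi_i$ as a vertex. In that case $\g\varpi_i=\varpi_i$.

(1) The point $\la=\sum_{t_i>t_0}t_i\varpi_i$ lies in $\cV^\g$ at bounded distance from $\mu(z)$, and $\beta(\la,z)=\ip\la{\mu(z)}\ge|\la|^2$. Hence $|\la|\le m_\g(z)$, and $m$ is bounded on our subset. By Lemma \ref{lem: height}(6), its points have the form $\delta z_0$ with $\delta\in\Gamma$ and $z_0$ in a fixed compact set. The element $\delta^{-1}\g\delta$ moves $z_0$ into another fixed compact set, so it takes finitely many values. Thus $\delta$ lies in finitely many cosets $G_\g(F)\delta_j$.

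(2) Suppose $t_i>t_0+1$. Represent $\varpi_i$ by a cocharacter of $G_\g$, and take $a\in G_\g(F_u)$ as in Lemma \ref{lem: height}(4). Then $(ax,y)\in\cD$, and $\mu(ax,y)=\mu(z)-\varpi_i$ by Proposition \ref{prop: mu}(1). Repeat until all $t_i\le t_0+1$, and apply (1).
\end{proof}

\subsection{Centralizers}

\begin{lemma}\label{lem: centralizer}
Let $\g$ be completely reducible, $H=G_\g$ and $M=Z_G(A_\g)$.
\begin{enumerate}
\item An $F$-character of $H$ that is trivial on $A_\g$ is trivial. In particular $H$ is unimodular.
\item $A_M=A_\g$, the element $\g$ is completely reducible in $M$, and $\cV^\g=(\fa_M/\fa_G)\times\cV_M^\g$.
\item If $MN$ is a parabolic $F$-subgroup with Levi factor $M$, then $1-\mathrm{Ad}(\g)$ is invertible on $\mathrm{Lie}\,N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use two facts on smooth connected affine $F$-groups \cite[\S C.2]{CGP}: maximal split tori are rationally conjugate, and any two pseudo-parabolic $F$-subgroups contain a common one.

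Suppose that $\xi\ne1$ is trivial on $A_\g$. It is nontrivial on each maximal split torus $S\subset H$. Let $\la_S\in X_*(S)_\Q$ be dual to $\xi|_S$, and fix $\la=\la_S$. For $h\in H(F)$, the two facts show that the points $\la$ and $h\la$ of $\cV$ are represented by $H(F)$-conjugates $\la_1,\la_2$ of $\la$ in one maximal split torus $S'$. Then $\ip{\la_{S'}}{\la_i}=|\la_i|^2=|\la_{S'}|^2$, so $\la_1=\la_2=\la_{S'}$.

Thus $H(F)\subset P_\la$. Likewise $H(F)\subset P_{-\la}$. The split unipotent groups $U_H(\pm\la)$ therefore have no nontrivial rational points, so they are trivial and $\la$ is central in $H$ \cite[\S2.1]{CGP}. This contradicts $\xi|_{A_\g}=1$. Unimodularity follows by taking $\xi=\det\mathrm{Ad}$.

(2) We have $\g\in M$ and $H\subset M$. So $A_M$ is a central split torus of $H$, and every point of $\cV^\g$ is represented in $M$. The claims follow.

(3) Let $\la\in X_*(A_\g)$ contract $N$. A point of $N(F)$ fixed by $\g$ is joined to $1$ by its $\la$-orbit. It therefore lies in $H\subset M$, and is trivial. Filter $N$ by the subgroups $N_j$ of $\la$-weight at least $j$. The quotient $N_j/N_{j+1}$ is $M$-equivariantly the weight $j$ space of $\mathrm{Lie}\,N$. Suppose that $\g$ has a nonzero fixed vector there, with $j$ maximal. Then $n\mapsto n^{-1}\g n\g^{-1}$ is bijective on $N_{j+1}(F)$. So the vector lifts to a fixed point of $N_j(F)$, a contradiction.
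\end{proof}

By Lemmas \ref{lem: compact}(2) and \ref{lem: centralizer}(1), $O_\g(f)$ is defined for completely reducible $\g$, and its integrand has compact support.

\section{\bf Descents}\label{sec: descents}

In this section we fix $\g\in\Gamma$, $y\in\cG$, an open subgroup $U\subset U_0$, and a subgroup $Z$ of finite index in $\Gamma_\g\cap yUy^{-1}$. We drop $y$ from the notation and define $Z$-equivariant Lipschitz maps
\[
\phi(x)=x+\mu(x),\qquad\phi_\g(x)=x+\mu_\g(x).
\]
Call a subset of $X$ \emph{small} if it is relatively compact modulo $Z$. By Lemma \ref{lem: compact}(1),
\begin{equation}\label{eq: small}
\text{a set on which $m_\g(x)$ and $d(x,\g x)$ are bounded is small.}
\end{equation}

\subsection{A fixed point index}
Let $B$ be $X$ or $X_\g$, and let $\psi$ be an equivariant Lipschitz map between two such spaces. An \emph{approximation} of $\psi$ is an equivariant, augmentation-preserving cellular chain map $\psi_\#$ such that $\psi_\#\sigma$ is supported at uniformly bounded distance from $\psi(\sigma)$.

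Approximations exist by induction on dimension. Indeed, a reduced cycle supported in a convex set bounds in the smallest subcomplex containing that set, and equivariance is achieved by averaging over the finite groups $Z_\sigma$.

Suppose that $\psi:B\to B$ and that all sublevel sets of $d(x,\psi x)$ are small. Write $[a:\sigma]$ for the coefficient of $\sigma$ in a chain $a$, and define the finite sum
\[
\ind_Z(\psi)=\sum_{\sigma\in Z\backslash B}\frac{(-1)^{\dim\sigma}}{|Z_\sigma|}\,[\psi_\#\sigma:\sigma].
\]

\begin{lemma}\label{lem: index}
The index does not depend on the approximation. Moreover:
\begin{enumerate}
\item If the distance from $x$ to the geodesic $[\psi_0x,\psi_1x]$ has small sublevel sets, then $\ind_Z(\psi_0)=\ind_Z(\psi_1)$.
\item If $\psi(X)\subset X_\g$, then $\ind_Z(\psi)=\ind_Z(\psi|_{X_\g})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,b$ be equivariant maps in opposite directions between two chain groups. Suppose that the pairs $(\sigma,\tau)$ with $[a\sigma:\tau][b\tau:\sigma]\ne0$ form finitely many orbits. Then $ab$ and $ba$ have the same weighted trace, namely the sum of $[a\sigma:\tau][b\tau:\sigma]/|Z_\sigma\cap Z_\tau|$ over these orbits.

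Neighborhoods of geodesics are convex. So in (1) the filling argument gives an equivariant chain homotopy $h$ between the approximations, with $h\sigma$ supported at bounded distance from $[\psi_0x,\psi_1x]$ for $x\in\sigma$. Apply the first paragraph to $h$ and $\partial$. The case $\psi_0=\psi_1$ gives the independence. For (2), apply it to approximations of $\psi:X\to X_\g$ and of the inclusion.
\end{proof}

\subsection{Truncation}
We only use real numbers $R>0$ that are not the minimum of $m_\g$ on a closed cell of $X_\g$, for any $y$. This excludes a countable set. Let $X_\g(R)$ be the union of the closed cells on which $m_\g>R$, and put $C_R=C_*(X_\g,X_\g(R))$. By \eqref{eq: small}, this is a bounded complex of finitely generated projective $\C Z$-modules.

\begin{proposition}\label{prop: truncation}
\begin{enumerate}
\item The complex $C_R$ is quasi-isomorphic to $\cS^\g$ over $\C Z$, compatibly with the projections $C_{R'}\to C_R$ for $R'\ge R$.
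\item For large $R$, an approximation of $\phi_\g|_{X_\g}$ induces an endomorphism of $C_R$ homotopic to the identity. Hence $\ind_Z(\phi_\g|_{X_\g})=\chi_Z(\cS^\g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A closed cell not contained in $X_\g(R)$ has an interior point with $m_\g<R$. Since $m_\g$ is convex on cells, radial projection from such points retracts $\{m_\g>R\}$ by deformation onto $X_\g(R)$. Now consider the open set
\[
E_R=\{(\la,x)\in\cT^\g\times X_\g:\beta(\la,x)>R\}.
\]
It projects onto $\cT^\g$ with nonempty convex fibers. It also projects onto $\{m_\g>R\}$. By concavity in $\la$, the fibers of this second projection are convex and contain no antipodal pair, so they are contractible. Projections from an open subset of a product are Serre microfibrations, and a microfibration with contractible fibers is a weak equivalence \cite[Lemma 2.2]{We}. Using singular chains we get quasi-isomorphisms
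\begin{equation}\label{eq: zigzag}
\cS^\g\simeq\mathrm{Cone}(\cT^\g\to\mathrm{pt})\longleftarrow\mathrm{Cone}(E_R\to X_\g)\longrightarrow C_*(X_\g,\{m_\g>R\})\simeq C_R,
\end{equation}
natural with respect to inclusions.

(2) We have $m_\g\circ\phi_\g=2m_\g$. So for large $R$ the approximation preserves the chains of $X_\g(R)$ and has zero diagonal there. Along $[x,\phi_\g x]$ we have $m_\g\ge m_\g(x)$. Hence the homotopy to the identity constructed in Lemma \ref{lem: index} maps chains of $X_\g(R')$ to chains of $X_\g(R)$ when $R'-R$ is large. The induced endomorphism therefore becomes homotopic to the identity after composition with $C_{R'}\to C_R$. By (1), this projection is a homotopy equivalence.
\end{proof}

\subsection{Descent to the centralizer}

\begin{theorem}\label{thm: index}
The index of $\g\phi:X\to X$ is defined, and $\ind_Z(\g\phi)=\chi_Z(\cS^\g)$.
\end{theorem}

\begin{proof}
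Let $\pi:X\to X_\g$ be the nearest point projection. We apply Lemma \ref{lem: index}(1) to the pairs $(\g\phi,\g\phi_\g)$ and $(\g\phi_\g,\pi\phi_\g)$. The theorem then follows from Lemma \ref{lem: index}(2) and Proposition \ref{prop: truncation}, as $\phi_\g$ preserves $X_\g$.

By invariance and Lemma \ref{lem: height}(3), there is $c$ such that replacing $x$ by $\g^{\pm1}x$ changes $m$ and $m_\g$ by at most $c$, and changes $\beta(\la,x)$ by at most $c|\la|$ for $\la\in\cV^\g$. Fix $r>0$. Write $\mu=\mu(x)$ and $\la=\mu_\g(x)$. Proposition \ref{prop: mu}(1) gives
\[
\beta(\mu,x)=|\mu|^2,\qquad\beta(\la,x)=|\la|^2\le\ip\la\mu.
\]

\smallskip
\noindent\underline{First pair.} Suppose that $\g^{-1}x$ is within $r$ of the point $x'$ with parameter $t\in[0,1]$ on $[x+\mu,x+\la]$. Then $m(x')\le|\mu|+r+c$ and $m_\g(x')\le|\la|+r+c$. On the other hand, Lemma \ref{lem: height}(2) gives
\[
\beta(\mu,x')\ge(2-t)|\mu|^2,\qquad\beta(\la,x')\ge2|\la|^2.
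\]
Hence $(1-t)|\mu|\le r+c$ and $|\la|\le r+c$. It follows that
\[
d(x,x')\le(1-t)|\mu|+t|\la|\le2(r+c).
\]
So $d(x,\g x)$ is bounded, and such $x$ form a small set by \eqref{eq: small}.

\smallskip
\noindent\underline{Second pair.} Suppose that $x$ is within $r$ of a point $x'$ on $[\g(x+\la),\pi(x+\la)]$. Since $X_\g$ contains a ray in the direction $\la$, the projection $\pi$ does not decrease $\beta(\la,\cdot)$. By concavity, $\beta(\la,x')\ge2|\la|^2-c|\la|$. Hence $|\la|\le r+c$.

The distance from $\pi x$ to $\pi\g x=\g\pi x$ is constant. So $x$ is within a bounded distance $r'$ of a point $x''\in[\g x,\pi\g x]$. Along this segment the distance to $X_\g$ decreases at unit speed, starting from $d(x,X_\g)$. Therefore $d(\g x,x'')\le r'$ and $d(x,\g x)\le2r'$. Again \eqref{eq: small} applies.
\end{proof}

\begin{proposition}\label{prop: coefficient}
If $\g$ is not completely reducible, then $\chi_Z(\cS^\g)=0$. If it is, and $Z\subset H(F)$ with $H=G_\g$, then $H(F_u)^1$ has an Euler--Poincar\'e measure and
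\[
\chi_Z(\cS^\g)=(-1)^{\dim A_\g/A_G}\,\mu_\EP(Z\backslash H(F_u)^1).
\]
\end{proposition}

\begin{proof}
In the first case some point of $\cT^\g$ has no antipode in $\cT^\g$. Geodesics to that point contract $\cT^\g$, so $\cS^\g$ is acyclic.

In the second case, Lemma \ref{lem: centralizer}(2) shows that $\cT^\g$ is the join of $\cT_M^\g$ and the unit sphere of $\fa_M/\fa_G$, on which $Z$ acts trivially. So $\cS^\g$ is a shift of $\cS_M^\g$ by $\dim A_\g/A_G$, up to quasi-isomorphism. Both sides of the formula are multiplicative in the index of $Z$, so we may shrink $Z$ and assume that $G=M$.

By Lemma \ref{lem: centralizer}(1), $H(F_u)^1=H(F_u)\cap G(F_u)^1$, and $H(F_u)^1A_G(F_u)$ has finite index in $H(F_u)$. By Lemma \ref{lem: compact}(2), $H(F_u)^1$ therefore acts properly and cocompactly on $X_\g$. It contains $Z$ as a lattice, by Conrad's theorem. Proposition \ref{prop: truncation}(1) gives
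\[
\chi_Z(\cS^\g)=\sum_{\sigma\in Z\backslash X_\g,\ \sigma\not\subset X_\g(R)}\frac{(-1)^{\dim\sigma}}{|Z_\sigma|}.
\]
Let $R\to\infty$ and use \eqref{eq: EP}.
\end{proof}

\section{\bf The Trace Formula}\label{sec: TF}

\subsection{Proof of Theorem \ref{thmA}}\label{subsec: proof A}
Choose $U\subset U_0$ such that $f$ is $U$-biinvariant, and put $Y=\cG/U$. Then $\Gamma$ has finitely many orbits on $Y$, and $f$ acts on $\C[Y]$ by
\[
T_f(y')=\vol(U)\sum_yf(y^{-1}y')\,y.
\]

Form the complexes \eqref{eq: zigzag} with $\g=1$ for each $y\in Y$, and take the direct sum. This identifies $\cS\otimes\C[Y]$ with a bounded complex $\mathbf C_R=\oplus_yC_{R,y}$ of finitely generated projective $\C\Gamma$-modules. So $H_*(\Gamma,\cS\otimes\C[Y])$ is the homology of the finite dimensional complex $(\mathbf C_R)_\Gamma$.

Suppose that $R'-R$ exceeds the function $c$ on the support of $f$. Then $E_{R',y'}\subset E_{R,y}$ whenever $f(y^{-1}y')\ne0$. By the naturality of \eqref{eq: zigzag}, the action of $f$ is induced by $1\otimes T_f:\mathbf C_{R'}\to\mathbf C_R$.

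Choose a $\Gamma$-equivariant family $\Phi=(\Phi_y)$ of approximations of the maps $\phi_y(x)=x+\mu(x,y)$. These maps double $m$. So for large $R$, with $R'-R$ fixed, $\Phi$ induces a map $\mathbf C_R\to\mathbf C_{R'}$. It is a homotopy inverse of the projection, by Proposition \ref{prop: truncation}(2). Hence $L_c^G(f)$ is the alternating trace of $(1\otimes T_f)\Phi$ on $(\mathbf C_R)_\Gamma$, that is,
\[
L_c^G(f)=\vol(U)\sum_{(\sigma,y)\bmod\Gamma}\frac{(-1)^{\dim\sigma}}{|\Gamma_{(\sigma,y)}|}\sum_{\g\in\Gamma}f(y^{-1}\g y)\,[\g\Phi_y\sigma:\sigma].
\]
Here we may sum over all cells of $X\times Y$. Indeed, for $R$ large the cells with $m>R$ contribute nothing, since $\phi_y$ doubles $m$ while the relevant $\g$ change it by a bounded amount. So the sum has finitely many nonzero terms. Grouping them by the class of $\g$ and using Theorem \ref{thm: index}, we get
\begin{equation}\label{eq: pre}
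L_c^G(f)=\vol(U)\sum_{[\g]}\ \sum_{y\in\Gamma_\g\backslash Y}f(y^{-1}\g y)\,\chi_{\Gamma_\g\cap yUy^{-1}}(\cS^\g).
\end{equation}

By Proposition \ref{prop: coefficient}, only completely reducible classes contribute. Replacing $\Gamma_\g$ by $G_\g(F)$ multiplies the inner sum by $\iota(\g)$. Now group the points $y$ by their $G_\g(\A^u)$-orbits. The numbers $\chi_Z(\cS^\g)$ for the orbit of $y$ add up to
\[
(-1)^{\dim A_\g/A_G}\,\chi(G_\g)\big/\vol\big(G_\g(\A^u)\cap yUy^{-1}\big).
\]
This proves the first formula.

The term of degree $j$ in $\cS$ is the sum of the $\C[\Gamma/P(F)]$ over the standard $P=MN$ with $\dim A_M/A_G=j$. The group $N(F)$ is locally finite, so it has no higher homology over $\C$, and it is dense in $N(\A^u)$. Integration over $N(\A^u)$ therefore identifies $H_i(P(F),C_c^\infty(\cG))$ with the unnormalized induction of
\[
\delta_P\otimes H_i\big(M(F),C_c^\infty(M(\A^u))\big).
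\]
By induction on the semisimple $F$-rank, $H_i(\Gamma,C_c^\infty(\cG))$ is admissible and vanishes for large $i$, and
\begin{equation}\label{eq: tits}
L_c^G(f)=\sum_P(-1)^{\dim A_M/A_G}L^M(f_P).
\end{equation}
Induction is transitive, so M\"obius inversion gives the second formula. \qed

\subsection{Proof of Theorem \ref{thmB}}\label{subsec: simple}
We first recall the source of \eqref{eq: harder}. If $d_u=0$, then $G(F)\backslash G(\A)$ is compact, there is no higher homology, and the formula is immediate.

Let $d_u>0$. Harder's theorem \cite{Ha77} says that the homology of a $u$-arithmetic congruence subgroup vanishes in degrees other than $0$ and $d_u$, and that in degree $d_u$ it is the multiplicity space of $\St_u$ in the cusp forms. (For compact quotients see also \cite[XIII]{BW}.) The identification regards a top cycle as a compactly supported function on which the Iwahori--Hecke algebra at $u$ acts by the sign character. So it commutes with Hecke operators. The homology in degree $0$ is the trivial representation, by strong approximation.

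(1) For $P\ne G$, the function $f_P$ vanishes in the cocenter. So $L^G(f)=L_c^G(f)$ by \eqref{eq: tits}. Let $\g$ be completely reducible with $A_\g\ne1$. After conjugation, $M=Z_G(A_\g)$ is the Levi factor of a proper standard $P$. By Lemma \ref{lem: centralizer}(3), the map $n\mapsto n^{-1}\g n\g^{-1}$ is a bijection of $N(\A^u)$ with constant Jacobian. So $O_\g(f)$ is a multiple of the orbital integral of $f_P$ at $\g$ in $M$, and it vanishes.

(2) Take $f=e_U\otimes\bigotimes_{v\in\Sigma\setminus\{u\}}f_v$. If $\pi_v$ is not Steinberg, let $f_v$ be the matrix coefficient that acts as a rank one projector on $\pi_v$. If $\pi_v=\St_v$, let $f_v=(-1)^{d_v}f_v^\EP$, where $f^\EP_v$ is the Euler--Poincar\'e function \cite[\S2]{Ko}, \cite[III.4]{SS}.

The trace of $f_v^\EP$ is $1$ on the trivial representation and $(-1)^{d_v}$ on $\St_v$. It is $0$ on the other irreducible unitary representations and on properly induced ones. In both cases $f_v(1)=\deg\pi_v$, and $f_v$ is elliptic by the density theorem \cite{HL}. Also $\chi(G)=(-1)^{d_u}\deg(\St_u)\vol(G(F)\backslash G(\A))$. By \eqref{eq: harder}, it suffices to show that only $\g=1$ contributes to \eqref{eq: pre}.

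The elliptic cocenter lies in the rigid cocenter \cite[Theorem A]{CH}. So we may replace each $f_v$ by a function with the same class that is supported on compact elements. If $f(y^{-1}\g y)\ne0$, then some positive power $\g^n$ lies in $Z=\Gamma_\g\cap yUy^{-1}$. It is central in $Z$ and acts trivially on $\cS^\g$. As in \cite{Sta}, the Hattori--Stallings rank of $\cS^\g$ is then invariant under translation by $\g^n$. This rank is supported on finitely many classes, so $\chi_Z(\cS^\g)=0$ unless $\g$ has finite order.

That order is a power of $p$, because $\g$ is conjugate into $U_w$. Since $[F:F^p]=p$ and $G$ is simply connected, a theorem of Gille \cite{Gi} puts $\g$ in the unipotent radical of a parabolic $F$-subgroup. If $\g$ is completely reducible it also lies in a Levi factor, so $\g=1$. \qed

\subsection{Application to discrete series}
The appendix by Beuzart-Plessis to \cite{GHS} globalizes a discrete series representation up to its cuspidal support. Theorem \ref{thmA} gives the representation itself, with its asymptotic multiplicity.

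\begin{corollary}\label{cor: limit}
Let $G$ be simple and let $u,v,w$ be distinct places. Fix a compact open subgroup $U\subset G(\A^{u,v,w})$, and let $U_n\subset G(F_w)$ be compact open subgroups decreasing to $1$. For an irreducible unitary representation $\pi$ of $G(F_v)$, let $m_n(\pi)$ be its multiplicity in $\cA_u(G)^{UU_n}$. Then
\[
\vol(UU_n)\,m_n(\pi)\longrightarrow|\chi(G)|\deg\pi,
\]
where $\deg\pi=0$ if $\pi$ is not square-integrable.
\end{corollary}

\begin{proof}
By Theorem \ref{thmA}, $L^G$ is a Radon measure. The set $\{g_w=1\}$ is null for each of its terms except $\chi(G)f(1)$. Apply it to $f_v\otimes1_{UU_n}$. By dominated convergence,
\[
\vol(UU_n)\sum_{\pi'}m_n(\pi')\tr\pi'(f_v)\longrightarrow|\chi(G)|f_v(1).
\]
We finish by the argument of DeGeorge and Wallach. If $\limsup\vol(UU_n)m_n(\pi)>0$, then $\tr\pi(h*h^*)\le C\|h\|_2^2$ for all $h$, so $\pi$ is square-integrable. If $\pi$ is square-integrable, take for $f_v$ a pseudo-coefficient \cite{HL}. Its trace is nonzero only on $\pi$ and on finitely many non-tempered representations, and the latter contribute nothing in the limit.
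\end{proof}

\section{\bf Inner Forms}\label{sec: inner}

In this section $G$ is simple and $G'$ is its twist by a class $\xi\in H^1(F,G_\ad)$. We use that $H^1$ of a simply connected semisimple group vanishes over $F$ \cite{Ha75} and over every $F_v$ \cite{BT}.

\subsection{Regular terms}

\begin{lemma}\label{lem: regular}
If $f$ and $f'$ match, then the regular semisimple classes contribute equally to $L_c^G(f)$ and $L_c^{G'}(f')$.
\end{lemma}

\begin{proof}
We compare the classes over one regular $F$-point $t$ of the common adjoint quotient. By symmetry we may assume that some $\g\in G(F)$ lies over $t$. Its centralizer is a torus $T$, and $\iota(\g)=1$. Put $\Lambda=X^*(T)$.

The number $\chi(T)$ vanishes unless $T(F_u)^1$ is compact. So we may assume that $H^0(F,\Lambda)=H^0(F_u,\Lambda)$. As $H^1(\cdot,\Lambda)$ is the cokernel of $H^0(\cdot,\Lambda_\Q)\to H^0(\cdot,\Lambda_\Q/\Lambda)$, the map $H^1(F,\Lambda)\to H^1(F_u,\Lambda)$ is injective. Tate--Nakayama duality gives an exact sequence
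\begin{multline*}
H^1(F,T)\to\oplus_vH^1(F_v,T)\to H^1(F,\Lambda)^\vee\\
\to H^2(F,T)\to\oplus_vH^2(F_v,T)\to H^0(F,\Lambda)^\vee,
\end{multline*}
with $H^i(F_v,T)=H^{2-i}(F_v,\Lambda)^\vee$ for $i=1,2$. It follows that the map
\[
\rho_i:H^i(F,T)\to\oplus_{v\ne u}H^i(F_v,T)
\]
is surjective with finite kernel for $i=1$, and injective for $i=2$.

The source of $\rho_1$ parametrizes the rational classes over $t$, and its target parametrizes the classes in $\cG$ over $t$. So $t$ contributes
\[
(-1)^{\dim A_T}\,\chi(T)\,|\ker\rho_1|\prod_{v\ne u}SO_t(f_v),
\]
where $SO_t$ is the stable orbital integral. If $G'(F)$ has an element over $t$, the same formula holds for $G'$, with the same torus. It remains to show that such an element exists when the product is nonzero.

In that case $G'(F_v)$ has an element over $t$ for each $v\ne u$, so $\xi_v$ comes from $H^1(F_v,T_\ad)$. Let $\partial$ denote the boundary maps to the flat cohomology group $H^2(F,Z(G))$. The image of $\partial\xi$ in $H^2(F,T)$ lies in $\ker\rho_2=0$. Hence $\partial\xi=\partial\eta$ for some $\eta\in H^1(F,T_\ad)$. The vanishing of $H^1$ for all inner twists of $G$ makes $\partial$ injective on $H^1(F,G_\ad)$. So $\xi$ is the image of $\eta$, and twisting by $\eta$ carries $\g$ into $G'(F)$.
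\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
(1) Write $D=L_c^G(f)-L_c^{G'}(f')$. Let $J$ be the set of completely reducible classes in $G(F)$ or $G'(F)$ that have $\chi(G_\g)\ne0$ and whose adelic orbits meet the support of $f$ or $f'$. It is finite by the proof of \eqref{eq: pre}. Choose representatives $\g_j$, and write $D=\sum_{j\in J}b_j$ as in Theorem \ref{thmA}.

Let $E/F$ be a finite normal extension over which $G$ and $G'$ split and every $\g_j$ lies in a Borel subgroup. Let $\mathcal W$ be the infinite set of places that split completely in the separable part of $E$. We discard finitely many of them, so that the following holds for $w\in\mathcal W$: the two groups are split and identified over $\cO_w$, we have $f_w=f'_w=e_{G(\cO_w)}$, and every $\g_j$ lies in $G(\cO_w)$.

A place of $E$ over $w$ has the same residue field as $w$. So the reduction of $\g_j$ lies in a rational Borel subgroup. If $I_w\subset G(\cO_w)$ is an Iwahori subgroup, it follows that
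\[
q_j(w)=O_{\g_j}(e_{I_w})/O_{\g_j}(e_{G(\cO_w)})>0.
\]

For a finite set $W\subset\mathcal W$, replace $f_w$ and $f'_w$ by $e_{I_w}$ for all $w\in W$. This changes $D$ into $\sum_jb_j\prod_{w\in W}q_j(w)$. We claim that
\begin{equation}\label{eq: iwahori}
\sum_{j\in J}b_j\prod_{w\in W}q_j(w)=0\qquad\text{if }W\ne\emptyset.
\end{equation}

Fix $w\in W$ and a strictly dominant element $a$ of the split torus at $w$. Let $h=e_{I_w}ae_{I_w}$. It is invertible in the Iwahori--Hecke algebra, and $h^n$ is supported on $I_wa^nI_w$. Let $g$ lie in this double coset, with $n\ge1$. Then $g^k\in I_wa^{nk}I_w$ for all $k\ge1$, so the eigenvalues of $\mathrm{Ad}(g)$ and $\mathrm{Ad}(a^n)$ have the same absolute values. Thus $g$ is regular semisimple.

Let $D_n$ be the difference obtained by using $h^n$ at $w$. By Lemma \ref{lem: regular}, $D_n=0$ for $n\ge1$. By admissibility, $D_n=\tr(Bh^n)$ for a fixed operator $B$ on a finite dimensional space on which $h$ is invertible. The Cayley--Hamilton theorem gives $D_0=0$, which is \eqref{eq: iwahori}. (This use of powers goes back to Casselman \cite{Ca}.)

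Discard finitely many more places, so that the span $V\subset\C^J$ of the vectors $q(w)$ does not change when any finite set of places is removed. Then $V$ is spanned by each of infinitely many disjoint finite sets of places. By multilinearity, \eqref{eq: iwahori} gives
\[
\sum_jb_j\,v_{1,j}\cdots v_{k,j}=0\qquad(k\ge1,\ v_1,\dots,v_k\in V).
\]
In particular $\sum_jb_jq_j(w)^k=0$ for all $k\ge1$. Since no $q_j(w)$ vanishes, this also holds for $k=0$. So $D=0$.

\smallskip
(2) Choose $u\in\Sigma$, and use Euler--Poincar\'e functions on both groups at each $v\in\Sigma\setminus\{u\}$. They match, for the following reason. The orbital integral of $f_v^\EP$ at a regular element with centralizer $T$ is $\vol(T(F_v))^{-1}$ if $T$ is anisotropic, and $0$ otherwise. (The proof on the building in \cite[\S2]{Ko} is valid in any characteristic.) For anisotropic $T$ we have $H^2(F_v,T)=0$. So the argument of Lemma \ref{lem: regular} shows that the stable class occurs in both groups, and consists of $|H^1(F_v,T)|$ classes in each.

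These functions are elliptic, so $L=L_c$ on both sides. By strong approximation, no constituent of $\cA(G)$ is trivial at a place with $d_v>0$, and likewise for $G'$. Hence (1) and \eqref{eq: harder} give
\[
\tr(f\mid\cA_\Sigma(G))=\pm\tr(f\mid\cA_\Sigma(G'))\qquad(f\in C_c^\infty(G(\A^\Sigma))),
\]
with a sign independent of $f$. Both representations are admissible and semisimple. By linear independence of characters they are isomorphic, and both are zero if the sign is negative. \qed

\section{\bf Examples}\label{sec: ex}

Let $F=\Fq(t)$, and give $G(\cO_v)$ volume $1$ for $v\ne u$. In the first two examples $u=\infty$. The quotient of the tree by $G(\Fq[t])$ is then a half-line, so $L_c^G$ vanishes on spherical functions. We check this against Theorem \ref{thmA}.

\subsection{The $SL_2$ case}
Let $q$ be odd and let $f$ be the unit of the spherical Hecke algebra. The contributing classes are as follows, and the total is $0$.
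\[
\begin{array}{|c|c|c|}
\hline
G_\g&\text{number of classes}&\text{contribution of each}\\
\hline\hline
SL_2&2&1/(1-q^2)\\
\hline
\text{split torus}&(q-3)/2&-1/(q-1)\\
\hline
\text{torus split by }\mathbb F_{q^2}&(q-1)/2&1/(q+1)\\
\hline
\end{array}
\]

\subsection{Inseparable classes in $GL_2$}
Let $f$ be the characteristic function of the integral matrices whose determinant generates $(t)$. The characteristic polynomials that occur are $x^2-ax+bt$, with $a\in\Fq[t]$ and $b\in\Fq^\times$.

There are $(q-1)^2$ reducible ones, each contributing $-q/(q-1)^2$. The irreducible ones with $\deg a\ge1$ split at $\infty$ and contribute $0$. For the $q(q-1)$ polynomials with $a\in\Fq$, the ring $\Fq[t][\g]=\Fq[\g]$ is a polynomial ring, and each contributes $1/(q-1)$. The total is $-q+q=0$.

When $p=2$, the classes with $a=0$ are inseparable and contribute $1$ in all. So the formula would be false if it were restricted to semisimple classes.

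\subsection{Simple supercuspidal representations}
Let $G$ be split and simple, with degrees $e_1,\dots,e_r$. Take $u=0$, so that $\chi(G)=\prod_i(1-q^{e_i})^{-1}$. Let $f_\infty$ be the idempotent of an affine generic character of the pro-$p$ Iwahori subgroup, and let $f_v=e_{G(\cO_v)}$ at the other places.

The function $f_\infty$ is elliptic and $\int f=0$. As in the proof of Theorem \ref{thmB}(2), only $\g=1$ contributes. Since $f(1)=\prod_i(q^{e_i}-1)$, we get $\tr(f\mid\cA_u(G))=1$. This recovers the cusp form predicted in \cite{Gr}, which underlies the Kloosterman sheaves of \cite{HNY}.

\end{document}
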